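\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Irreducible characters and Stein's method]{The typical size of an irreducible character and Stein's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible character $\chi$ of level $\ell$ of a compact classical group of rank $n$ satisfies $\ee|\chi(g)|\leq C(\log(2+\min(n,\ell)))^{-1/4}$ under Haar measure, although $\ee|\chi(g)|^2=1$. The exponent is optimal. As an application, we determine which sequences of irreducible characters of compact connected Lie groups tend to zero in probability. We also show that in large rank the exponential limit law of $|\Tr(U)|^2$ is shared by no other irreducible character of a classical group, up to duals and twists.
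\end{abstract}

\maketitle

\section{Introduction}

This paper studies the distribution of $\chi(g)$, where $g$ is a Haar distributed element of a compact Lie group and $\chi$ is an arbitrary irreducible character. The defining character of $U(n)$ is well understood. It is asymptotically complex normal \cite{DS}, so $|\Tr(U)|^2$ is asymptotically exponential. Fulman and Ross \cite{FR} obtained an error term by Stein's method, and the super-exponential rate conjectured in \cite{CD} follows from \cite{CJL}. Like the trace, every irreducible character has mean square one and is an eigenfunction of the Laplacian. So one may ask, in the spirit of \cite{F}, which other characters have a nondegenerate limit law. We show that in large rank only the characters of bounded level can.

Let $G$ be one of $U(n)$, $Sp(2n)$, $Spin(2n+1)$, $Spin(2n)$, and let $V_0$ be its defining representation, of dimension $n$, $2n$, $2n+1$, $2n$ respectively. The \emph{level} $\ell(\chi)$ of an irreducible character is the least $\ell$ such that its representation, possibly twisted by a one dimensional representation, occurs in $(V_0\oplus V_0^*)^{\otimes\ell}$. If there is no such $\ell$, the level is infinite. Here is the main result.

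\begin{theorem}\label{main}
For each $0<q<2$ there is a constant $C_q$ such that for every group $G$ as above and every irreducible character $\chi$ of $G$,
\[
\ee|\chi(g)|^q\leq \frac{C_q}{\big(\log(2+\min(n,\ell(\chi)))\big)^{q/4}}.
\]
\end{theorem}

\noindent{\it Remark:} There is no restriction on the size or shape of the highest weight. Since $\chi(1)\leq(2n+1)^{\ell(\chi)}$, the bound also holds with $\log\chi(1)/\log(2n+1)$ in place of $\ell(\chi)$.
\medskip

The closest earlier results concern two families of characters of $U(n)$. The characters of the exterior powers are the coefficients of the characteristic polynomial. Najnudel, Paquette and Simm \cite{NPS} solved a problem of Diaconis and Gamburd \cite{DG} about them by proving the following.

\begin{theorem}[\cite{NPS}]\label{nps}
Let $U$ be Haar distributed on $U(n)$. The random variables $(\log(1+k))^{1/4}|\Tr(\wedge^kU)|$, for $1\leq k\leq n/2$ and $n\geq2$, form a tight family, and so do their reciprocals.
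\end{theorem}

See also \cite{SZ} for the limit $n=\infty$, and \cite{AN} for the limit law when $k$ is somewhat smaller than $n$. For the symmetric powers, smallness of the character is the random matrix form, stated by Wang and Xu \cite{WX}, of Harper's ``beyond square-root'' conjecture. Verreault and Xu \cite{VX} recently proved this with no restriction on $k/n$. We know of no earlier result of this kind that applies to all highest weights. Since $\wedge^k$ has level $k$ when $k\leq n/2$, Theorem~\ref{nps} shows that for $U(n)$ the bound of Theorem~\ref{main} is attained, up to a constant, at every level up to $n/2$.

In Section~\ref{chars} we deduce a necessary and sufficient condition for a sequence of irreducible characters of arbitrary compact connected Lie groups to tend to zero in probability (Theorem~\ref{crit}). We also show that, for classical groups of growing rank, $|\chi(g)|^2$ is asymptotically exponential only in the case treated by Fulman and Ross (Theorem~\ref{expo}).

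We end the introduction with the sources of the method. The appearance of $(\log)^{-1/4}$ through a barrier event and a ballot theorem is due to Harper \cite{H}, in the setting of random multiplicative functions. Weighted trace moments and a change of measure are used in \cite{VX}. Our integration by parts goes back to Johansson \cite{J}, and is closely related to the heat kernel form of Stein's method in \cite{DoSt}, \cite{FR}. The truncation inserted in it was suggested by the splitting of a Fermi gas into left and right movers \cite{ML}. The main new steps are Lemmas~\ref{remove} and~\ref{stein}. They work directly with the measure $|\chi(g)|^2dg$, and need no generating function for $\chi$.

\section{General theorem}\label{general}

By Weyl's formulas a character is a ratio of determinants. In this section we bound the low moments of such ratios.

Angles lie in $[-\pi,\pi]$, with Lebesgue measure normalized to have mass one. Fix $n$. A \emph{system} is one of five orthonormal families $(e_x)$, whose indices we call \emph{frequencies}. The \emph{unitary} system is $e_x=e^{ix\theta}$, $x\in\Lambda=\ZZ+(n-1)/2$. For the four \emph{real} systems, $\Lambda$ is $\ZZ$ or $\ZZ+1/2$, and either
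\[
e_x=\sqrt2\sin(x\theta)\quad(x\in\Lambda,\ x>0)\qquad\text{or}\qquad e_x=\sqrt2\cos(x\theta)\quad(x\in\Lambda,\ x\geq0),
\]
except that $e_0=1$. The \emph{ground set} $I$ of a system consists of its $n$ frequencies of least absolute value. It is the set of frequencies with $|x|\leq w$, where $w=\max I$. For a finite set $B$ of frequencies let
\[
\Psi_B(\theta_1,\dots,\theta_{|B|})=(|B|!)^{-1/2}\det\big(e_x(\theta_j)\big)_{x\in B,\ j\leq|B|}.
\]
These functions are orthonormal for each value of $|B|$. We write $\pp_B$ and $\ee_B$ for probability and expectation under the density $|\Psi_B|^2$, and $P_B$ for the projection onto the span of $(e_x)_{x\in B}$. Put $\tilde B=B$ in the unitary system and $\tilde B=B\cup(-B)$ in a real system.

By Weyl's integration formula, the eigenangles of a Haar matrix have law $\pp_I$. The system is the unitary one for $U(n)$, the integer sines for $Sp(2n)$, the half-integer sines for $SO(2n+1)$, and the integer cosines for $SO(2n)$. Fix one of these four, call it the \emph{Haar system}, and write $\Psi_0,\pp_0,\ee_0$ for the objects attached to its ground set.

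\begin{theorem}\label{gen}
Let $0<q<2$, $2\leq K\leq n$ and $L=\lfloor\sqrt K/3\rfloor$. Let $A$ be a set of $n$ frequencies of a system with ground set $I$, this system being real if and only if the Haar system is real. In the unitary case assume that no integer translate of $A$ has more elements in $I$ than $A$ has. Suppose that either
\begin{enumerate}
\item[(a)] the system of $A$ is not the Haar system, or
\item[(b)] it is the Haar system, and $\big||x|-w\big|>L$ for some $x\in A\triangle I$.
\end{enumerate}
Then $\ee_0|\Psi_A/\Psi_0|^q\leq C_q(\log K)^{-q/4}$.
\end{theorem}

Put $Z=|\Psi_A/\Psi_0|$ and $d=|A\setminus I|$. By H\"older's inequality, every event $E$ satisfies
\begin{equation}\label{holder}
\ee_0[Z^q;E]\leq\pp_A(E)^{q/2}\,\pp_0(E)^{1-q/2}.
\end{equation}
So we must find events which distinguish $\pp_A$ from $\pp_0$. The main case is (b), where there are three steps.
\begin{enumerate}
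\item[1.] Show that a quadratic function of the traces distinguishes the two measures, with error smaller than any power of $d$.
\item[2.] Show that the frequency $x$ in (b) acts on the traces like one added or subtracted eigenvalue.
\item[3.] The logarithm of the characteristic polynomial stays inside a barrier under $\pp_0$. At the extra eigenvalue, it can do so only if a certain walk stays essentially negative. Use Stein's method to bound the probability of this.
\end{enumerate}

Since $\ee_0Z^q\leq1$, we may assume that $K$ is larger than any given absolute constant. Constants $C$ depend at most on $q$, and on any parameter shown as a subscript.

For $k\geq1$ let $u_k(\theta)=e^{ik\theta}$ in the unitary case and $u_k(\theta)=2\cos(k\theta)$ in the real case. A trigonometric polynomial $f=\sum_{k\in\ZZ}f_ke^{ik\theta}$ is always assumed to be even in the real case. Put $S_f=\sum_jf(\theta_j)$, $p_k=S_{u_k}$ and $\mu_k=\ee_0p_k$. Since $\ee_BS_f=\sum_{x\in B}\langle fe_x,e_x\rangle$,
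\begin{equation}\label{mean}
\ee_Bp_k=0\ \text{ (unitary)},\qquad \ee_Bp_k=\pm\mathbf 1\{k/2\in B\}\ \text{ (real)},
\end{equation}
with the plus sign for cosines and the minus sign for sines.

There is an absolute constant $C_0$ such that for all $\theta$ and $1\leq N'<N$,
\begin{equation}\label{cos}
-C_0\leq\sum_{N'\leq k<N}\frac{\cos(2k\theta)}k\leq\log\min\Big(N,\frac1{|\sin\theta|}\Big)+C_0.
\end{equation}
Indeed the terms with $k\leq1/(2|\sin\theta|)$ lie in $[0,1/k]$, and the others have bounded sum by partial summation. For an integer $b\geq3$ and $t\geq0$, define
\[
X_t(\theta)=\sum_{k<b^t}\frac{\re\big((p_k-\mu_k)e^{-ik\theta}\big)}k,\qquad H_t=\sum_{k<b^t}\frac1k.
\]
Let $\sigma_t^2(\theta)$ be the sum over $b^{t-1}\leq k<b^t$ of $1/(2k)$ in the unitary case, and of $\cos^2(k\theta)/k$ in the real case. By \eqref{cos} we can fix an absolute $b$ such that $\frac14\log b\leq\sigma_t^2(\theta)\leq2\log b$ for all $t\geq1$ and all $\theta$. Set
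\[
T=\Big\lfloor\frac{\log K}{100\log b}\Big\rfloor,\qquad M=b^T\leq K^{1/100}.
\]

We quote two known results. The first is the moment theorem of \cite{DS}, in the range given in \cite{DE} and \cite{HR}. The second is the upper bound in Probability Result~1 of \cite{H}.

\begin{lemma}\label{mom}
Under $\pp_0$, every monomial in the variables $p_k-\mu_k$ and their conjugates, with indices summing to at most $n$, has the same expectation as if these variables were independent centered Gaussians with $\ee|p_k-\mu_k|^2=k$. The Gaussians are complex and rotation invariant in the unitary case, and real otherwise.
\end{lemma}

\begin{lemma}\label{ballot}
Let $N_1,\dots,N_s$ be independent centered Gaussians with variances in $[1/20,20]$, and let $a\geq1$. Then
\[
\pp(N_1+\dots+N_j\leq a+10\log j\text{ for all }j\leq s)\leq Ca/\sqrt s.
\]
\end{lemma}

If $Q$ is an operator on functions of one angle, let $\hat Q=\sum_jQ^{(j)}$, where $Q^{(j)}$ acts on $\theta_j$. Thus $\hat f$ is multiplication by $S_f$.

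\begin{lemma}\label{onebody}
In any system, let $|B\triangle I|\leq D$. Let $f$ be a trigonometric polynomial and let $Qe^{ix\theta}=\sum_kf_kc(x,k)e^{i(x+k)\theta}$ for $x\in\Lambda$, where $|c|\leq2$. If $Q$ preserves the span of the system, then
\[
\|\hat Q\Psi_B-\Tr(P_IQ)\Psi_B\|_2\leq\|(1-P_I)QP_I\|_{HS}+CD\|f\|_2.
\]
In particular,
\begin{equation}\label{var}
\big(\ee_B|S_f-\ee_IS_f|^2\big)^{1/2}\leq\Big(\sum_k|k||f_k|^2\Big)^{1/2}+CD\|f\|_2.
\end{equation}
\end{lemma}

\begin{proof}
Multilinearity of the determinant gives the orthogonal expansion
\begin{equation}\label{expand}
\hat Q\Psi_B=\Tr(P_BQ)\Psi_B+\sum_{x\in B,\ y\notin B}\pm\langle Qe_x,e_y\rangle\Psi_{(B\setminus\{x\})\cup\{y\}}.
\end{equation}
The last sum has norm $\|(1-P_B)QP_B\|_{HS}$. Each row and column of the matrix of $Q$ has norm at most $C\|f\|_2$, and replacing $B$ by $I$ affects at most $D$ rows and $D$ columns. This proves the first assertion.

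For the second take $Q=f$. On the span of the system, $P_I$ agrees with the projection $P$ of $L^2$ onto the span of $\{e^{ix\theta}:x\in\Lambda,|x|\leq w\}$. Finally $\|(1-P)fP\|^2_{HS}\leq\sum_k|k||f_k|^2$.
\end{proof}

The next two lemmas carry out Step 1. For a finite subset $S$ of $\Lambda$, let $v_S(k)=|\{x\in S:x+k\notin S\}|$. Note that $v_S(-k)=v_S(k)$.

\begin{lemma}\label{interval}
Let $m$ be larger than an absolute constant, and suppose that $\sum_{k=1}^{m-1}(m-k)v_S(k)\leq m^3/5$. Then $|S\triangle J|\leq7m$ for some, possibly empty, interval $J$ of $\Lambda$.
\end{lemma}

\begin{proof}
Let $\gamma(x)=|S\cap[x,x+m)|/m$. Counting pairs in a common window with one point in $S$ and one outside gives
\[
\sum_x\gamma(x)(1-\gamma(x))=\frac2{m^2}\sum_{k=1}^{m-1}(m-k)v_S(k)\leq\frac{2m}5.
\]
Let $J_0$ be the smallest interval containing $\{\gamma\geq3/4\}$. The function $\gamma$ has finite support and moves in steps of $0$ or $\pm1/m$. If $\gamma\leq1/4$ somewhere in $J_0$, then $\gamma$ takes each value $j/m\in(1/4,3/4)$ at least four times. This is impossible for large $m$, since $4\int_{1/4}^{3/4}y(1-y)\,dy=11/24>2/5$.

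So $\gamma>1/4$ on $J_0$ and $\gamma<3/4$ elsewhere, whence
\[
\sum_x|\gamma-\mathbf 1_{J_0}|\leq4\sum_x\gamma(1-\gamma)\leq2m.
\]
Let $J=J_0+\{0,\dots,m-1\}$. Then $|S\setminus J|\leq\sum_{x\notin J_0}\gamma(x)\leq2m$. Since $\sum_x\gamma(x)=|S|$, we also have $|J|\leq|S|+3m$, and so $|J\setminus S|\leq5m$.
\end{proof}

\begin{lemma}\label{quad}
There is an absolute $d_0$ with the following property. Suppose $d\geq d_0$, and set
\[
m=\lfloor d/8\rfloor,\qquad Y=m^{-3}\sum_{k=1}^{m-1}(m-k)|p_k|^2.
\]
If $|B\triangle A|\leq1$, then for every $s\geq1$,
\[
\pp_0(Y>0.17)\leq C_sd^{-s},\qquad\pp_B(Y<0.19)\leq C_sd^{-s}.
\]
\end{lemma}

\begin{proof}
We first check that $\delta=|\tilde A\triangle J|\geq d$ for every interval $J$. In the unitary case, adding or deleting at most $\delta$ points turns $J$ into an interval $J'$ of size $n$. The assumption on translates gives $2d\leq|A\triangle J'|\leq2\delta$. In the real case, if $J$ misses one of the two closed half-lines then $\delta\geq n\geq d$. Otherwise the frequencies in $J$ form an initial segment, which differs from $A$ in at most $\delta$ points. It therefore differs from $I$ in at most $\delta$ points, and again $2d\leq2\delta$. As $7m<d$, Lemma~\ref{interval} yields $\sum_{k<m}(m-k)v_{\tilde A}(k)>m^3/5$.

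By \eqref{expand}, $\Var_B(p_k)=\sum_{x\in B}\|(1-P_B)u_ke_x\|_2^2$. In the unitary case this is $v_B(k)$. In the real case $u_ke_x=e_{x+k}\pm e_{|x-k|}$ unless $x\in\{0,k\}$, so it is $v_{\tilde B}(k)+O(1)$. In both cases it is $v_{\tilde A}(k)+O(1)$. Thus $\ee_BY\geq1/5-O(1/m)$, whereas $\ee_0Y=1/6+O(1/m)$ by Lemma~\ref{mom} and \eqref{mean}.

It now suffices to prove that, in any system and for any $B$ with $|B\triangle I|=O(m)$, the $s$th cumulant of $Y$ under $\pp_B$ is $O_s(m^{1-s})$ for $s\geq2$. For then $\ee_B(Y-\ee_BY)^{2s}=O_s(m^{-s})$, and Markov's inequality gives both assertions.

We have $\ee_Be^{S_f}=\det(\langle e^fe_x,e_y\rangle)_{x,y\in B}$. Expanding the logarithm, as in \cite{So}, shows that the joint cumulant of $S_{h_1},\dots,S_{h_r}$ is
\[
\sum_{j=1}^r\frac{(-1)^{j-1}}j\sum_{(R_1,\dots,R_j)}\Tr(P_Bh_{R_1}\cdots P_Bh_{R_j}),\qquad h_R=\prod_{i\in R}h_i.
\]
The inner sum is over ordered partitions of $\{1,\dots,r\}$. Taking all $h_i=1$ shows that the coefficients sum to zero when $r\geq2$.

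In the unitary case take $h_\nu=e^{ik_\nu\theta}$ with $0<|k_\nu|<m$. All the traces vanish unless $\sum k_\nu=0$. In that event each counts the points of $B$ which stay in $B$ under at most $r$ shifts of size $O_r(m)$, so it equals $|B|+O_r(m)$. In the real case take $h_\nu=u_{k_\nu}$. A trace on the even or odd functions equals $\frac12\Tr(\cdot)\pm\frac12\Tr(\cdot\,\mathcal R)$ computed on $L^2$, where $\mathcal R$ is the reflection $\theta\mapsto-\theta$ and $P_B$ is replaced by the projection onto $\{e^{ix\theta}:x\in\tilde B\}$. Expand each $h_\nu$ into two exponentials. The first trace is handled as in the unitary case. In the second, at most one $x$ contributes for each choice of signs. Using \eqref{mean} for $r=1$, we conclude that in all cases a joint cumulant of $p_{k_1},\dots,p_{k_r}$, some possibly conjugated, has modulus at most
\begin{equation}\label{cum}
C_r\Big(1+m\sum_{\pm}\mathbf 1\{\pm k_1\pm\dots\pm k_r=0\}\Big).
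\end{equation}

By the formula of Leonov and Shiryaev \cite{LS}, the joint cumulant of $|p_{k_1}|^2,\dots,|p_{k_s}|^2$ is a sum over partitions of the $2s$ factors. Each partition contributes the product of the cumulants of its blocks. Only those partitions occur for which the following graph is connected: the vertices are the blocks, and edge $i$ joins the blocks containing the two factors of $|p_{k_i}|^2$.

Fix such a partition and a rooted spanning tree of its graph. Insert \eqref{cum} and expand. A term with the factor $m^j$ imposes one linear equation for each of $j$ blocks. Working from the leaves to the root, the equation of each such block other than the root determines the variable $k_i$ on the edge to its parent. So there are at most $m^{s-j+1}$ solutions with all $k_i<m$. The sum over $k_1,\dots,k_s$ is therefore $O_s(m^{s+1})$. Each coefficient in $Y$ is at most $m^{-2}$, so the $s$th cumulant of $Y$ is $O_s(m^{1-s})$.
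\end{proof}

From now on $F=\Phi(p_1,\dots,p_M)$, where $\Phi$ is a bounded, real, Lipschitz function on Euclidean $\mathbb C^M$ (unitary case) or $\mathbb R^M$ (real case). This defines $F$ for any number of angles. For $\eps=\pm1$ put
\[
F^{\eps,\theta}=\Phi\big(p_1+\eps u_1(\theta),\dots,p_M+\eps u_M(\theta)\big)=\sum_{l\in\ZZ}F_le^{il\theta}.
\]
The coefficients $F_l$ depend on $\eps$ and are functions of the angles. By Parseval's identity, pointwise,
\begin{equation}\label{pars}
\sum_ll^2|F_l|^2\leq4M^3\Lip(\Phi)^2.
\end{equation}

Lemma~\ref{remove} is Step 2.

\begin{lemma}\label{remove}
Assume (b), and let $\eps=1$ if $x\in A$ and $\eps=-1$ if $x\notin A$. If $\Phi\geq0$, then
\[
\ee_AF\leq2d\sup_{|B\triangle A|=1}\ \sup_\theta\ \ee_BF^{\eps,\theta}+\frac{CM^{3/2}\Lip(\Phi)}{\sqrt L}.
\]
\end{lemma}

\begin{proof}
Write $A_y=A\triangle\{y\}$ and $\Gamma_y=\int F^{\eps,\theta}e_y(\theta)\overline{e_x(\theta)}\,d\theta$. We use the following fact. The orthogonal projection of $e_y\otimes\Psi_B$ onto the antisymmetric functions is $\pm(|B|+1)^{-1/2}\Psi_{B\cup\{y\}}$ if $y\notin B$, and is zero if $y\in B$.

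Suppose that $x\in A$. Since $F\Psi_A$ is antisymmetric, $\ee_AF=\pm\sqrt n\langle F\Psi_A,e_x\otimes\Psi_{A_x}\rangle$. Write the angles as $(\theta,\omega)$, so that $F(\theta,\omega)=F^{1,\theta}(\omega)$. The Laplace expansion $\Psi_A=n^{-1/2}\sum_{y\in A}\pm e_y\otimes\Psi_{A_y}$ gives
\begin{equation}\label{part}
\ee_AF=\sum_{y\in A}\pm\langle\Gamma_y\Psi_{A_y},\Psi_{A_x}\rangle.
\end{equation}

Suppose instead that $x\notin A$. For $\omega\in[-\pi,\pi]^n$ we have
\[
\Psi_A(\omega)=\pm\sqrt{n+1}\int\Psi_{A_x}(\theta,\omega)\overline{e_x(\theta)}\,d\theta,\qquad F(\omega)=F^{-1,\theta}(\theta,\omega).
\]
Multiply the Fourier series of $F^{-1,\theta}$, which is even in the real case, by $\overline{e_x}$. This gives $F^{-1,\theta}\overline{e_x(\theta)}=\sum_y\Gamma_y\overline{e_y(\theta)}$. By \eqref{pars} the convergence is uniform in $\theta$ and in the $n+1$ angles, so we may set the first angle equal to $\theta$. Since $\Gamma_y\Psi_{A_x}$ is antisymmetric,
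\begin{equation}\label{hole}
\ee_AF=\pm\sqrt{n+1}\sum_y\langle\Gamma_y\Psi_{A_x},e_y\otimes\Psi_A\rangle=\sum_{y\notin A}\pm\langle\Gamma_y\Psi_{A_x},\Psi_{A_y}\rangle.
\end{equation}

In each of \eqref{part} and \eqref{hole}, exactly $d$ terms have $y\in A\triangle I$. As $|e_xe_y|\leq2$, the Cauchy-Schwarz inequality bounds each of these by twice the supremum in the statement. In every other term, one of $|x|,|y|$ exceeds the other by more than $L$. Moreover $|\Gamma_y|\leq C(|F_{x-y}|+|F_{x+y}|)$. So these terms contribute at most
\[
C\sum_{|l|>L}\|F_l\Psi_{A_x}\|_2\leq C\Big(\sum_{|l|>L}l^{-2}\Big)^{1/2}\Big(\ee_{A_x}\sum_ll^2|F_l|^2\Big)^{1/2},
\]
and \eqref{pars} completes the proof.
\end{proof}

For Step 3 we need an approximate Stein identity under $\pp_B$. The important feature is that its main error term involves $F$ only through $\ee_BF^2$. Let $\partial_fF$ be the derivative of $\Phi$ in the direction $(kf_{-k})_{1\leq k\leq M}$, evaluated at $(p_1,\dots,p_M)$.

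\begin{lemma}\label{stein}
In the Haar system, let $|B\triangle I|\leq D\leq M$. Let $f$ be a real trigonometric polynomial of degree at most $M$ with $f_0=0$, and let $\Phi$ be $C^1$. Then
\[
\big|\ee_B[(S_f-\ee_0S_f)F-\partial_fF]\big|\leq C\|f\|_2\Big(D\sqrt{\ee_BF^2}+\frac{M^3\Lip(\Phi)}{\sqrt n}\Big).
\]
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_B$. For an odd real function $\varphi$ define
\[
Q_\varphi e^{ix\theta}=\sum_kf_k\sgn(k)\varphi(x+k/2)e^{i(x+k)\theta}.
\]
This operator is skew-symmetric. In the real case it commutes with reflection, so it preserves the span of the system. Let $r=w-M$ and
\[
\varphi(x)=\max(-1,\min(1,x/r)),\qquad\varphi_1(x)=x/r,\qquad\varphi_2=\varphi_1-\varphi.
\]
If $|x|\leq w<|x+k|$ and $|k|\leq M$, then $\sgn(k)\varphi(x+k/2)=1$. Hence $(1-P_I)(f-Q_\varphi)P_I=0$. Also $\re\Tr(P_I(f-Q_\varphi))=\ee_0S_f$. Apply Lemma~\ref{onebody} to $f-Q_\varphi$, and take the real part of the inner product with $F\Psi$. This gives
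\begin{equation}\label{s1}
\big|\ee_B[(S_f-\ee_0S_f)F]-\re\langle\hat Q_\varphi\Psi,F\Psi\rangle\big|\leq CD\|f\|_2\sqrt{\ee_BF^2}.
\end{equation}
We treat the two parts of $Q_\varphi=Q_{\varphi_1}-Q_{\varphi_2}$ separately.

Let $g=-i\sum_k\sgn(k)f_ke^{ik\theta}$, a real function. Then $Q_{\varphi_1}=r^{-1}(g\,\partial_\theta+g'/2)$. Since $|\Psi|^2$ is periodic, integration by parts gives
\[
\re\langle\hat Q_{\varphi_1}\Psi,F\Psi\rangle=-\frac1{2r}\ee_B\sum_jg(\theta_j)\partial_{\theta_j}F.
\]
This is the expected derivative of $\Phi$ in the random direction $(-S_{gu_k'}/(2r))_{k\leq M}$. In the unitary case, $gu_k'$ has constant term $-kf_{-k}$ and $2r=n+O(M)$. In the real case it is even, has constant term $-2kf_{-k}$, and $2r=2n+O(M)$. Its degree is at most $2M$, its $L^2$ norm is at most $2M\|f\|_2$, and $|B|=n+O(M)$. So by \eqref{mean} and \eqref{var}, $-S_{gu_k'}/(2r)$ is within $CM^2\|f\|_2/n$ of $kf_{-k}$ in $L^2(\pp_B)$. Therefore
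\begin{equation}\label{s2}
\big|\re\langle\hat Q_{\varphi_1}\Psi,F\Psi\rangle-\ee_B\partial_fF\big|\leq CM^3\|f\|_2\Lip(\Phi)/n.
\end{equation}

For the other part write $\Psi(\theta,\omega)=\sum_{x\in\tilde B}e^{ix\theta}\psi_x(\omega)$. The Laplace expansion shows that $\|\psi_x\|_2^2\leq1/|B|$ and $\sum_x\|\psi_x\|_2^2=1$. Also $F(\theta,\omega)=\sum_lF_l(\omega)e^{il\theta}$, with $\eps=1$. By symmetry in the angles,
\[
\langle\hat Q_{\varphi_2}\Psi,F\Psi\rangle=|B|\sum_k\sum_{x,y\in\tilde B}f_k\sgn(k)\varphi_2(x+k/2)\langle F_{y-x-k}\psi_x,\psi_y\rangle.
\]
In the complex conjugate of this sum, exchange $x$ with $y$ and $k$ with $-k$. It follows that $2\re\langle\hat Q_{\varphi_2}\Psi,F\Psi\rangle$ equals
\[
|B|\sum_k\sum_{x,y\in\tilde B}f_k\sgn(k)\big[\varphi_2(x+k/2)-\varphi_2(y-k/2)\big]\langle F_{y-x-k}\psi_x,\psi_y\rangle.
\]
The bracket has modulus at most $|y-x-k|/r$. It vanishes unless $|x|$ or $|y|$ exceeds $w-2M$, and $\tilde B$ has only $O(M)$ such elements. For fixed $k$ and $x$, the Cauchy-Schwarz inequality and \eqref{pars} give
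\[
\sum_y|y-x-k|\,|\langle F_{y-x-k}\psi_x,\psi_y\rangle|\leq2M^{3/2}\Lip(\Phi)|B|^{-1/2}.
\]
The same holds for the sum over $x$ with $y$ fixed. Since $\sum_k|f_k|\leq\sqrt{2M}\|f\|_2$, we obtain
\begin{equation}\label{s3}
|\re\langle\hat Q_{\varphi_2}\Psi,F\Psi\rangle|\leq CM^3\|f\|_2\Lip(\Phi)/\sqrt n.
\end{equation}
The lemma follows from \eqref{s1}, \eqref{s2} and \eqref{s3}.
\end{proof}

Next we use Stein's method to transfer Lemma~\ref{ballot} to $\pp_B$. Let $C_1=3\log b+7$, so that $3H_t+4\log t\leq C_1t$ for $t\geq1$. Put $J_t(a)=[-a-C_1t,\ a+4\log t]$.

\begin{lemma}\label{walk}
In the Haar system, let $|B\triangle I|\leq D$, where $2\leq D\leq3T$. Let $t_0$ be the least integer with $b^{t_0}\geq D^2$. Let $W$ be a $C^1$ function of $(p_k)_{k<b^{t_0}}$, with values in $[0,1]$ and Lipschitz constant at most $T$. Then for all $\theta$, $\eps=\pm1$ and $a\geq1$,
\[
\ee_B\big[W;\ \eps X_t(\theta)\in J_t(a)\text{ for }1\leq t\leq T\big]\leq\frac{C(a+t_0)}{\sqrt T}\sqrt{\ee_BW}+CK^{-2/5}.
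\]
\end{lemma}

\begin{proof}
Abbreviate $\eps X_t(\theta)$ to $X_t$ and $\sigma_t(\theta)$ to $\sigma_t$. As $K$ is large, $t_0<T$ and $D\leq M$. Let $\kappa_t:\mathbb R\to[0,1]$ be a $C^1$ function with $|\kappa_t'|\leq2$, equal to one on $J_t(a)$ and to zero outside $J_t(a+1)$. Let $N_t$ be independent centered Gaussians of variance $\sigma_t^2$, and define
\[
h_T=\kappa_T,\qquad h_t(x)=\kappa_t(x)\,\ee h_{t+1}(x+N_{t+1}).
\]
Then $\|h_t'\|_\infty\leq2T$. We claim that
\begin{equation}\label{hb}
\|h_t\|_\infty\leq C(a+t)/\sqrt T.
\end{equation}
For $t>T/2$ this is trivial. For $t\leq T/2$ we may assume that $x\geq-a-1-C_1t$. Then $h_t(x)$ is at most the probability that $N_{t+1}+\dots+N_{t+j}\leq C(a+t)+4\log j$ for all $j\leq T/2$. After dividing by $\sqrt{\log b}$, Lemma~\ref{ballot} gives \eqref{hb}.

For $t_0\leq t\leq T$ put $\Pi_t=W\prod_{s=t_0}^t\kappa_s(X_s)$ and $U_t=\ee_B[\Pi_{t-1}h_t(X_t)]$, where $\Pi_{t_0-1}=W$. The quantity to be bounded is at most $U_T$. By \eqref{hb}, $U_{t_0}\leq C(a+t_0)T^{-1/2}\ee_BW$.

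Fix $t_0\leq t<T$, and let $\eta(x,\cdot)$ be the bounded solution of the Stein equation
\[
\sigma_{t+1}^2\partial_y\eta(x,y)-y\eta(x,y)=h_{t+1}(x+y)-\ee h_{t+1}(x+N_{t+1}).
\]
The standard bounds for bounded test functions \cite[Lemma 2.4]{CGS} give $|\eta|+|\partial_y\eta|\leq C\|h_{t+1}\|_\infty$. Applied to $h'_{t+1}$, they give $|\partial_x\eta|\leq CT$.

Let $\xi=X_{t+1}-X_t$. Then $\xi=S_f-\ee_0S_f$, where
\[
f=\eps\sum_{b^t\leq k<b^{t+1}}\frac{\re(e^{-ik\theta}u_k)}k,\qquad\|f\|_2\leq Cb^{-t/2}.
\]
The direction $(kf_{-k})$ is supported on $b^t\leq k<b^{t+1}$. So $\partial_f\Pi_t=\partial_fX_t=0$, while direct computation gives $\partial_f\xi=\sigma_{t+1}^2$. With $F=\Pi_t\,\eta(X_t,\xi)$ it follows that
\[
U_{t+1}-U_t=\ee_B[\partial_fF-\xi F].
\]
Here $|F|\leq C(a+t)T^{-1/2}W$, and the Lipschitz constant is at most $CT$. By Lemma~\ref{stein},
\[
|U_{t+1}-U_t|\leq Cb^{-t/2}\Big(\frac{D(a+t)}{\sqrt T}\sqrt{\ee_BW}+\frac{M^3T}{\sqrt n}\Big).
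\]
Now sum over $t\geq t_0$, using $Db^{-t_0/2}\leq1$, $M\leq K^{1/100}$ and $n\geq K$.
\end{proof}

The last lemma provides the barrier under Haar measure. Define
\[
R=\max_{1\leq t\leq T}\Big(\sup_\theta|X_t(\theta)|-H_t-4\log t\Big)_+.
\]
This is a $2$-Lipschitz function of $(p_1,\dots,p_M)$.

\begin{lemma}\label{barrier}
For $0\leq a\leq T$, we have $\pp_0(R\geq a)\leq Ce^{-a/2}$.
\end{lemma}

\begin{proof}
We may assume $a\geq1$. Fix $t$, and put $H=H_t$ and $u=a-1+4\log t$. By Lemma~\ref{mom}, $X_t(\theta)$ has Gaussian moments up to order $n/M$, with variance $V=(H+s(\theta))/2$. Here $s=0$ in the unitary case, and $s(\theta)=\sum_{k<b^t}\cos(2k\theta)/k\leq H$ in the real case.

Apply Markov's inequality to the moment of order $2j$, where $j=\lfloor(H+u)^2/(2V)\rfloor=O(T^2)$. Since $(2j-1)!!\leq C(2j/e)^j$,
\[
\pp_0(|X_t(\theta)|\geq H+u)\leq C\exp\Big(-\frac{(H+u)^2}{H+s(\theta)}\Big)\leq Ce^{-H+s(\theta)-u}.
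\]
By \eqref{cos}, $\int e^{s(\theta)}d\theta\leq Ct$. So the set $\{\theta:|X_t(\theta)|\geq H+u\}$ has expected measure at most $Ctb^{-t}e^{-u}$. If $\sup|X_t|\geq H+u+1$, then Bernstein's inequality $\sup|X_t'|\leq b^t\sup|X_t|$ shows that this set contains an arc of length $b^{-t}/(H+u+1)$. Hence
\[
\pp_0\big(\sup|X_t|\geq H+a+4\log t\big)\leq Ct(t+a)t^{-4}e^{-a}.
\]
Summing over $t$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gen}]
It suffices to show that $\ee_0Z^q\leq CT^{-q/4}$. If $d\geq T$, apply \eqref{holder} to $\{Y\leq0.17\}$ and to its complement. Lemma~\ref{quad} then gives $\ee_0Z^q\leq C/d\leq C/T$. So assume that $d<T$.

Suppose first that (a) holds. By \eqref{mean}, the numbers $\alpha_k=\ee_Ip_k-\mu_k$, $k\leq M$, form a nonzero sequence of period two with values in $\{0,\pm1,\pm2\}$. Let
\[
S=\sum_{T<k\leq M}\frac{\alpha_k(p_k-\mu_k)}k,\qquad\Sigma=\ee_IS=\sum_{T<k\leq M}\frac{\alpha_k^2}k.
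\]
Then $\Sigma$ is of order $T$. By \eqref{var}, $\ee_A(S-\Sigma)^2\leq CT$, so $\pp_A(S<\Sigma/2)\leq C/T$. By Lemma~\ref{mom}, $\pp_0(S\geq\Sigma/2)\leq C_sT^{-s}$ for every $s$. Thus \eqref{holder} gives $\ee_0Z^q\leq CT^{-q/2}$.

Now suppose that (b) holds, so that $d\geq1$. Fix a smooth function $\tau:\mathbb R\to[0,1]$ equal to one on $(-\infty,0.17]$ and to zero on $[0.18,\infty)$. Let $W$ be either $1$ or, if $d\geq d_0$, the variable $\tau(Y)$. In both cases $W$ is a $C^1$ function of $(p_k)_{k<d}$ with bounded Lipschitz constant. For $1\leq a\leq T$ we apply Lemma~\ref{remove} to
\[
F=W\min\big(1,(a+1-R)_+\big).
\]

Replacing each $p_k$ by $p_k+\eps u_k(\theta)$ increases $\eps X_t(\theta)$ by $H_t$ in the unitary case, and by $\sum_{k<b^t}2\cos^2(k\theta)/k$ in the real case. By \eqref{cos} this increase lies in $[H_t-C_0,2H_t]$. So $F^{\eps,\theta}$ vanishes unless $\eps X_t(\theta)\in J_t(a+1+C_0)$ for all $1\leq t\leq T$. Apply Lemma~\ref{walk} to $W^{\eps,\theta}$ with $D=2d+1$, noting that $t_0\leq Cd$. Together with Lemma~\ref{remove}, this yields
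\begin{equation}\label{key}
\ee_A[W;R\leq a]\leq\frac{Cd^2a}{\sqrt T}\sup_{|B\triangle A|=1}\sup_\theta\sqrt{\ee_BW^{\eps,\theta}}+CK^{-1/5}.
\end{equation}

The same replacement changes $\sqrt Y$ by at most $2/\sqrt m$. So, after enlarging $d_0$, the choice $W=\tau(Y)$ satisfies $\ee_BW^{\eps,\theta}\leq\pp_B(Y<0.19)\leq Cd^{-4}$. Let $E=\{Y\leq0.17\}$ if $d\geq d_0$, and let $E$ be the whole space otherwise. Then \eqref{key} and Lemma~\ref{quad} give
\[
\pp_A(E\cap\{R\leq a\})\leq\frac{Ca}{\sqrt T},\qquad\pp_A(R\leq a)\leq\frac{Cd^2a}{\sqrt T},\qquad\pp_0(E^c)\leq C_sd^{-2s}.
\]
Let $E_a=\{a-1\leq R<a\}$ for $a=1,\dots,T$. By Lemma~\ref{barrier}, $\pp_0(E_a)\leq Ce^{-a/2}$, and hence also $\pp_0(E_a\setminus E)\leq C_se^{-a/4}d^{-s}$. Apply \eqref{holder} to the events $E_a\cap E$, $E_a\setminus E$ and $\{R\geq T\}$. With $\beta=1-q/2$ we obtain
\[
\ee_0Z^q\leq C_s\sum_{a=1}^T\Big(\frac a{\sqrt T}\Big)^{q/2}e^{-\beta a/4}\big(1+d^{\,q-\beta s}\big)+Ce^{-\beta T/2}.
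\]
Choosing $s\geq q/\beta$ completes the proof.
\end{proof}

\section{The distribution of $|\chi(g)|$}\label{chars}

In this section we prove Theorem~\ref{main} and two consequences of it.

Any compact connected Lie group is a quotient of the product of a torus and simply connected compact simple groups $G_i$. An irreducible character $\chi$ pulls back to the product of a linear character and irreducible characters $\chi_i$ of the $G_i$. Define
\[
\operatorname{size}(\chi)=\sum_i\min\big(\operatorname{rank}G_i,\ \ell(\chi_i)\big).
\]
Here the level of a character of $SU(n)$ is that of any extension to $U(n)$; the modulus of the extension has the same distribution. A trivial character has level zero, and a nontrivial character of an exceptional group is given infinite level. For the finitely many groups with two classical descriptions, either one may be used.

\begin{theorem}\label{crit}
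Let $\chi^{(j)}$ be irreducible characters of compact connected Lie groups $G^{(j)}$. Under Haar measure, $\chi^{(j)}(g)$ tends to zero in probability if and only if $\operatorname{size}(\chi^{(j)})\to\infty$.
\end{theorem}

\begin{theorem}\label{expo}
For each $n$, let $\chi_n$ be an irreducible character of one of $U(n)$, $Sp(2n)$, $Spin(2n+1)$, $Spin(2n)$. Then $|\chi_n(g)|^2$ converges in distribution to a mean one exponential if and only if, for all large $n$, the group is $U(n)$ and $\chi_n(U)$ is $\Tr(U)$ or $\overline{\Tr(U)}$ times a power of $\det U$.
\end{theorem}

The representation theory used below can be found in \cite{FH}; the character formulas are in Lecture 24.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K=\min(n,\ell(\chi))$. Since $\ee|\chi|^q\leq1$, we may assume $K\geq9$, so that $L=\lfloor\sqrt K/3\rfloor\geq1$. Let $\lambda$ be the highest weight. For $Spin(2n)$ we may assume $\lambda_n\geq0$, after applying an outer automorphism. With $w$ taken from the Haar system of $G$, put
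\[
A=\{\lambda_j+w+1-j:1\leq j\leq n\}.
\]
For $U(n)$, twisting by the determinant translates $A$ and changes neither $|\chi|$ nor $\ell(\chi)$. So we may assume that $A$ satisfies the condition on translates in Theorem~\ref{gen}.

Weyl's character formula gives $|\chi|=|\Psi_A/\Psi_0|$, with exponentials for $U(n)$, sines for $Sp(2n)$ and $Spin(2n+1)$, and cosines for $Spin(2n)$ when $\lambda_n=0$. For $Spin(2n)$ with $\lambda_n>0$, it gives
\[
|\chi|\leq\frac{|\Psi_A^{\cos}|+|\Psi_A^{\sin}|}{\sqrt2\,|\Psi_0|}.
\]
By Theorem~\ref{gen}, it remains to check (b) for a numerator in the Haar system. In that case $\lambda$ has integer entries.

Suppose that (b) fails. Then $A$ contains every frequency with $|x|<w-L$ and none with $|x|>w+L$. For $U(n)$, this means that all but at most $2L+2$ of the $\lambda_j$ have a common value $c$, and that $\lambda_1-\lambda_n\leq2L$. For the other groups, it means that all but at most $L+1$ of the $\lambda_j$ equal $c=0$, and that $\lambda_1\leq L$. In both cases
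\[
\ell(\chi)\leq\sum_j|\lambda_j-c|\leq4L(L+1)\leq8L^2<K,
\]
which is a contradiction.
\end{proof}

Lemma~\ref{small} deals with the characters that Theorem~\ref{main} does not show to be small.

\begin{lemma}\label{small}
Let $\chi$ be a nontrivial irreducible character of a simply connected compact simple group $G$.
\begin{enumerate}
\item If $\ell(\chi)\leq N$, then $\ee|\chi|^8\leq C_N$.
\item If $\min(\operatorname{rank}G,\ell(\chi))\leq N$, then $\ee|\chi|\geq c_N>0$.
\item $\ee|\chi|\leq1-c$ for an absolute $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the representation. For part 1, pass to $U(n)$ if $G=SU(n)$. Then
\[
\ee|\chi|^8=\dim\operatorname{End}_G(V^{\otimes4})\leq\ee|2\re\Tr_{V_0}(g)|^{8\ell(\chi)},
\]
which is bounded uniformly in $n$ by Lemma~\ref{mom}.

For part 2, it suffices to show that the variables $|\chi|^2$, which have mean one, are uniformly integrable. For bounded level this follows from part 1. There are finitely many groups of bounded rank. On each of them $|\chi|$ is at most the order of the Weyl group divided by the modulus of the Weyl denominator. This bound is square integrable by Weyl's integration formula.

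For part 3, suppose that $\ee|\chi|\to1$ along a sequence. Then $\ee(|\chi|-1)^2\to0$, so $|\chi|^2\to1$ in $L^1$. By Theorem~\ref{main}, we may pass to a subsequence along which the rank or the level is bounded. Let $\chi_{ad}$ be the adjoint character. It is bounded if the rank is bounded. If the level is bounded, then $|\chi|^2\to1$ in $L^2$ by part 1, and $\|\chi_{ad}\|_2=1$. In either case $\ee[|\chi|^2\chi_{ad}]\to0$. But this expectation is at least one, since the complexified Lie algebra embeds in $V\otimes V^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
As $\ee|\chi|^2=1$, convergence to zero in probability is equivalent to $\ee|\chi|\to0$. By independence, $\ee|\chi|=\prod_i\ee|\chi_i|$, and every factor is at most one. If $\operatorname{size}(\chi)\leq N$, there are at most $N$ nontrivial factors, and part 2 of Lemma~\ref{small} bounds the product below in terms of $N$. If $\operatorname{size}(\chi)\geq N^2$, then either there are at least $N$ nontrivial factors, or some factor has rank and level at least $N$. Part 3 of Lemma~\ref{small} and Theorem~\ref{main} then give
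\[
\ee|\chi|\leq\max\big((1-c)^N,\ C(\log N)^{-1/4}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{expo}]
Sufficiency is the theorem of \cite{DS}. Conversely, suppose that the limit is exponential. By Theorem~\ref{main} the levels are bounded, so part 1 of Lemma~\ref{small} gives $\ee|\chi_n|^4\to2$. This expectation is the sum of the squares of the multiplicities in $V\otimes V^*$, where $V$ is the representation. It therefore equals $2$ for large $n$.

In particular $\dim V>1$. So $V\otimes V^*$ contains the trivial representation and the complexified Lie algebra $\mathfrak g$ of the commutator subgroup, and it can contain nothing else. Thus $\mathfrak g\to\mathfrak{sl}(V)$ is an isomorphism. For large $n$ this forces the group to be $U(n)$, and the restriction of $V$ to $SU(n)$ to be $V_0$ or $V_0^*$.
\end{proof}

{\it Remarks:}
\begin{enumerate}
\item For $k<N/2$, the exterior power $\wedge^k$ of $SO(N)$ is irreducible of level $k$. For $k=N/2$ it is a sum of two such representations. So Theorem~\ref{main} gives $\ee|\Tr(\wedge^kg)|\leq C(\log(2+k))^{-1/4}$ for all $k\leq N/2$. In particular the middle coefficient of the characteristic polynomial tends to zero in probability for $SO(N)$, as it does for $U(n)$.
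\item The optimality of Theorem~\ref{main} as a function of $\min(n,\ell)$ rests on Theorem~\ref{nps}, which concerns $U(n)$ and levels at most $n/2$. We have not proved matching lower bounds at higher levels or for the other groups.
\end{enumerate}

\end{document}
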